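\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[$\epsilon$-regularity on collapsed manifolds]{Flat minimal boundaries, gap theorems and $\epsilon$-regularity on collapsed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dive}{div}

\begin{document}

\begin{abstract}
In this paper, we prove De Giorgi's $\epsilon$-regularity theorem for almost minimizers of the perimeter with a constant that depends only on the dimension and on a lower bound for the sectional curvature. Nothing is assumed on the volume or the injectivity radius. We also show that the theorem fails under nonnegative Ricci curvature in every dimension $n\geq 8$. The main tool is a gap theorem for limits of minimizers on $k$-splitting $\RCD(0,n)$ spaces. As applications, in every dimension, homologically area-minimizing hypersurfaces in almost nonnegatively curved manifolds are smooth, and so are minimizing boundaries in manifolds which collapse, with sectional curvature bounded below, to a manifold of dimension at most $7$.
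\end{abstract}

\maketitle

\section{Introduction}

\subsection{$\epsilon$-regularity theorems without volume bounds}

De Giorgi's $\epsilon$-regularity theorem (\cite{DG61}) says that a perimeter minimizer in $\R^n$ which is close to a half-space in some ball has smooth boundary in a smaller ball. It is the basis of the regularity theory of minimal hypersurfaces. For $n\geq8$ the closeness assumption is needed, because singular minimizers exist (\cite{BDG69}). On a Riemannian manifold the theorem is normally applied in a coordinate chart, so it gives nothing uniform along a degenerating sequence of metrics. The problem of building a theory of minimal hypersurfaces which survives such degenerations was raised by Gromov, see \cite{Gro19} and the introduction of \cite{MS21}.

The strongest results in this direction are due to Ding (\cite{Din21}) and to Mondino and Semola (\cite{MS21}). They show that if $\Ric\geq-\delta$, a unit ball is Gromov-Hausdorff close to the unit ball of $\R^n$, and a minimizer is close to a half-space, then the minimizer is flat at all smaller scales. On a smooth manifold it is therefore smooth. An intrinsic form of Allard's theorem, with constants depending on two-sided curvature bounds and on the harmonic radius, is proved in \cite{ACSN25}. In all these theorems the ambient ball is almost Euclidean of full dimension, and in particular it is not collapsed. They leave open whether there is an $\epsilon$-regularity theorem under a lower curvature bound alone. In this article we answer this question. The answer is yes for sectional curvature and no for Ricci curvature.

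All manifolds below are complete, connected and without boundary, and $P$ denotes the perimeter.

\begin{defn}
Let $\Omega\subset M$ be open and $\Lambda\geq0$. A set $E$ of locally finite perimeter is a \emph{$\Lambda$-minimizer} in $\Omega$ if
\[
P(E;U)\leq P(F;U)+\Lambda\,\vol(E\triangle F)\qquad\text{whenever }E\triangle F\Subset U\Subset\Omega .
\]
We normalize $E$ so that, in $\Omega$, it is open and $\partial E$ is the support of its perimeter measure. A point of $\partial E$ is \emph{regular} if $\partial E$ is a $C^1$ hypersurface near it. Let $s=d(\cdot,E)-d(\cdot,M\setminus E)$ be the signed distance. For $x\in\partial E$ we put
\begin{equation}\label{beta}
\beta(x,r)=1-\frac1r\min\Bigl\{\max_{\overline B_r(x)}s,\ \max_{\overline B_r(x)}(-s)\Bigr\}.
\end{equation}
\end{defn}

Thus $\beta(x,r)$ is small when $E$ and its complement each contain a ball of radius almost $r$ whose center is within distance $r$ of $x$. This measures flatness without any reference to a model space. Near a regular point $\partial E$ is of class $C^{1,\alpha}$, and it is smooth if $\Lambda=0$ or if $E$ is an isoperimetric region.

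\begin{thm}\label{thm-sec}
For any $n\geq2$ and $\epsilon>0$, there is $\delta=\delta(n,\epsilon)>0$ with the following property. Let $M$ be an $n$-manifold with $\sec\geq-\delta$, let $E$ be a $\delta$-minimizer in $B_2(p)$, and suppose that $p\in\partial E$ and $\beta(p,1)\leq\delta$. Then every $x\in\partial E\cap B_\delta(p)$ is regular, and $\beta(x,r)\leq\epsilon$ for all $r\in(0,\frac12]$.
\end{thm}

The hypotheses force the ball $B_{\sqrt\delta}(p)$ to be close, at its own scale, to a ball in a product $\R\times Z$. The factor $Z$ may be singular, of any lower dimension, or a point. The next theorem shows that the sectional curvature cannot be replaced by the Ricci curvature, in any dimension in which singularities exist.

\begin{thm}\label{thm-example}
For any $n\geq8$ and $\delta>0$, there are a complete smooth metric on $\R^n$ with $\Ric\geq0$, a perimeter minimizer $E$ in the whole manifold, and a singular point $p\in\partial E$ such that $\lim_{R\to\infty}\beta(p,R)\leq\delta$.
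\end{thm}

A lower Ricci bound does suffice if almost Euclidean factors persist when one passes to smaller balls. For a point $p$ of a metric space, put
\[
\theta_k(p,r)=\frac1r\inf d_{GH}\bigl(B_r(p),B_r((0^k,z))\bigr),
\]
where the infimum is taken over all products $\R^k\times Z$ and all $z\in Z$. The following is the case $k=1$ of a condition of Huang and Huang (\cite[Definition 1.4]{HH24}).

\begin{defn}
Let $\Phi:\R^+\to\R^+$ be nondecreasing with $\lim_{t\to0}\Phi(t)=0$. The point $p$ satisfies the \emph{$(\Phi,\delta)$-generalized Reifenberg condition} if
\begin{equation}\label{GR}
\theta_k(p,r)\leq\Phi(\max\{\delta,\theta_k(p,R)\})\qquad\text{for all }k\geq1\text{ and }0<r\leq R\leq1 .
\end{equation}
\end{defn}

\begin{thm}\label{thm-Ric}
For any $n\geq2$, $\epsilon>0$ and $\Phi$ as above, there is $\delta=\delta(n,\epsilon,\Phi)>0$ with the following property. Let $M$ be an $n$-manifold with $\Ric\geq-\delta$, and let $p$ satisfy the $(\Phi,\delta)$-generalized Reifenberg condition. Let $E$ be a $\delta$-minimizer in $B_2(p)$ with $p\in\partial E$ and $\beta(p,1)\leq\delta$. Then $p$ is regular, and $\beta(p,r)\leq\epsilon$ for all $r\in(0,1]$.
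\end{thm}

If $\sec\geq-\delta$, then \eqref{GR} holds at every point with a function $\Phi$ that depends only on $n$ (\cite[Corollary 5.2]{LN20}, \cite[Proposition 5.4]{HH24}). So Theorem \ref{thm-sec} follows from Theorem \ref{thm-Ric}. Under a lower Ricci bound, \eqref{GR} also holds if $B_1(p)$ is almost Euclidean, which is the setting of \cite{Din21,MS21}. It holds as well if the conjugate radius is bounded below, or if the local universal cover is almost Euclidean (\cite[Propositions 5.5 and 5.6]{HH24}).

\subsection{A gap theorem for limits of minimizers}

In an almost Euclidean ball, the balls of all smaller radii are almost Euclidean too, and one can compare with the regularity theory of $\R^n$ at each scale. In a collapsed ball, new directions appear as the scale decreases, and the blow-up limits are $\RCD(0,n)$ spaces. We record a limit of minimizers by the limit of their signed distance functions. The resulting object $(X,p,s)$ is called a \emph{minimizing triple}, see Definition \ref{def-triple}, and $\beta(p,r)$ is defined for it by \eqref{beta}.

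\begin{thm}\label{thm-gap}
For any $n$ and $\eta>0$, there is $\epsilon_0=\epsilon_0(n,\eta)>0$ with the following property. Let $(X,p,s)$ be a minimizing triple such that $X=\R^k\times Y$ is $k$-splitting, where $1\leq k\leq n$. Let $x:X\to\R^k$ be the projection, with $x(p)=0$. Suppose that
\[
\theta_{k+1}(p,R)\geq\eta\quad\text{and}\quad\beta(p,R)\leq\epsilon_0\qquad\text{for all }R\geq1 .
\]
Then $s=\langle a,x\rangle$ for a unit vector $a\in\R^k$.
\end{thm}

The main step is Proposition \ref{prop-harm}. If $s$ is $\epsilon$-close to the coordinate of a line factor, then it is $C\epsilon^{4/3}$-close to a harmonic function. To prove this, we trap $s$ between two of its own translates along the line. One of them is superharmonic and the other is subharmonic, and minimality forces them to be close. No monotonicity formula and no Lipschitz approximation is used.

The use of the distance function in the regularity theory goes back to Caffarelli and C\'ordoba (\cite{CC93}), and it is central in \cite{Din21,MS21}. Linearizing in the height is the method of De Giorgi and Savin (\cite{Sav07}). The linearized problem is handled by the Liouville theorem of Huang and Huang (Theorem \ref{thm-HH} below). To pass from Theorem \ref{thm-gap} to Theorem \ref{thm-Ric}, we blow up at the first bad scale and use downward induction on the number of Euclidean factors. The same scheme is used for harmonic splitting maps in \cite{HH24}, following Cheeger, Jiang and Naber (\cite{CJN21}). For other rigidity theorems on minimizers in products of a line with an $\RCD$ space, see \cite{CM24,Cuc24}.

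\subsection{Applications of the $\epsilon$-regularity theorem}

Under collapse with a lower sectional curvature bound, the critical dimension $7$ refers to the limit and not to the manifold.

\begin{thm}\label{thm-seven}
Let $(M_i,p_i)$ be $n$-manifolds with $\sec\geq-1$ which converge in the pointed Gromov-Hausdorff sense to $(X,p)$, and let $\Lambda\geq0$. Let $E_i$ be $\Lambda$-minimizers in $B_1(p_i)$, and let $x_i\in\partial E_i$ be singular points converging to $x\in B_1(p)$. Then the tangent cone of $X$ at $x$ is not $\R^l$ for any $1\leq l\leq7$.

In particular, if $X$ is a Riemannian manifold with $1\leq\dim X\leq7$, then for large $i$ every $\Lambda$-minimizer in $B_1(p_i)$ is regular in $B_{1/2}(p_i)$.
\end{thm}

The bound $7$ is sharp, as is shown by the product of the Simons cone with a small flat torus.

\begin{cor}\label{cor-iso}
Let $M_i$ be closed $n$-manifolds with $\sec\geq-1$ which converge to a closed Riemannian manifold of dimension between $1$ and $7$, and let $a\in(0,\frac12)$. For large $i$, every isoperimetric region $E\subset M_i$ with $a\leq\vol(E)/\vol(M_i)\leq1-a$ has smooth boundary.
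\end{cor}

Homologically area-minimizing hypersurfaces in closed manifolds can be singular when $n\geq8$ (\cite{Sma99}). Almost nonnegative curvature rules this out in all dimensions.

\begin{thm}\label{thm-anc}
For any $n\geq2$, there is $\delta(n)>0$ with the following property. Let $M$ be a closed oriented $n$-manifold with $\diam(M)^2\sec\geq-\delta(n)$. If an integral $(n-1)$-cycle minimizes mass in its homology class, then its support is a smooth embedded hypersurface.
\end{thm}

\subsection{Some other remarks}

\begin{rem}
Our constants come from compactness arguments and are not explicit. What is uniform in Theorem \ref{thm-sec} is the threshold $\delta$ and the flatness at all scales. We do not claim a uniform bound on the second fundamental form. We also use minimality, and not only stationarity, so we do not obtain Allard's theorem for general varifolds.
\end{rem}

The paper is organized as follows. Section \ref{sec-2} collects background results and introduces minimizing triples. Section \ref{sec-3} contains the harmonic approximation and the proof of Theorem \ref{thm-gap}. Theorems \ref{thm-Ric} and \ref{thm-sec} are proved in Section \ref{sec-4}, and the applications in Section \ref{sec-5}. In Section \ref{sec-6} we prove Theorem \ref{thm-example}, using a path of metrics on $S^7$ which is constructed in the appendix.

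\section{Preliminary}\label{sec-2}

\subsection{Analysis on $\RCD(0,n)$ spaces}

A sequence of pointed $n$-manifolds with $\Ric\geq-\delta_i$, $\delta_i\to0$, and with renormalized volume measures subconverges to an $\RCD(0,n)$ space $(X,d,m,p)$. The class of these spaces is compact. We use the following standard facts.

\begin{itemize}
\item If $X$ contains a line, then $X=\R\times Z$ with the product distance and measure. The coordinate $t$ is harmonic, and $\langle\nabla f,\nabla t\rangle=\partial_tf$ a.e.\ for Lipschitz $f$ (\cite{Gig13}). We call $X$ \emph{$k$-splitting} if it splits off $\R^k$ in this way.
\item The measure is doubling and a Poincar\'e inequality holds, with constants depending only on $n$. Hence $|\nabla f|$ equals the slope of $f$ a.e.\ for Lipschitz $f$. Moreover, the Dirichlet problem on a ball with complement of positive measure is solvable, the comparison principle holds, and nonnegative subharmonic functions satisfy the mean value inequality (\cite{Che99,BB11}).
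\item Harmonic functions satisfy the interior gradient estimate (\cite{Jia14}). Upper and lower bounds on the Laplacian pass to locally uniform limits of equi-Lipschitz functions along converging spaces (\cite{AH17,AH18}).
\end{itemize}

The quantities $\theta_k(p,r)$ are continuous under this convergence. The center of a ball in $\R^k\times Z$, $k\geq1$, is its only circumcenter, so Gromov-Hausdorff approximations of such balls nearly preserve centers. Therefore, if $\theta_k(p,r)=0$ for all $r$, then $X$ contains an isometric copy of $\R^k$ through $p$, and $X$ is $k$-splitting.

\begin{thm}[{\cite[Theorem 3.8]{HH24}}]\label{thm-HH}
For any $n$ and $\eta>0$, there is $\alpha=\alpha(n,\eta)>0$ with the following property. Let $X=\R^k\times Y$ be a $k$-splitting $\RCD(0,n)$ space with $k\geq1$ and $\theta_{k+1}(p,R)\geq\eta$ for all $R\geq1$. Then every harmonic function $u$ on $X$ with $|u|\leq C(1+d(\cdot,p)^{1+\alpha})$ for some $C$ is an affine function of the $\R^k$-coordinates.
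\end{thm}

\subsection{The distance from a minimizing boundary}

For the classical theory of $\Lambda$-minimizers we refer to \cite{Mag12}. In particular, $\partial E$ satisfies a lower density bound and agrees with the reduced boundary up to an $\mathcal H^{n-1}$-null set. Hence its Minkowski content is its perimeter (\cite[Theorem 2.104]{AFP00}): for continuous $\chi$ with compact support in $\Omega$,
\begin{equation}\label{mink}
\lim_{\rho\to0}\frac1{2\rho}\int_{\{|s|<\rho\}}\chi=\int\chi\,dP(E;\cdot).
\end{equation}
The next lemma is a form of the Heintze-Karcher inequality \cite{HK78}. For $\Lambda=0$, compare \cite[Lemma 3.1]{Din21} and \cite{MS21}.

\begin{lem}\label{lem-dist}
Suppose that $\Ric\geq-\kappa$ with $\kappa\geq0$, that $E$ is a $\Lambda$-minimizer in $B_{2R}(p)$, and that $p\in\partial E$. Put $\Lambda'=\Lambda+\kappa R$. Then:
\begin{enumerate}
\item $\Delta|s|\leq\Lambda'$ weakly on $B_R(p)\setminus\partial E$.
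\item For any $\sigma>0$, any Lipschitz $\chi\geq0$ with compact support in $B_R(p)$, and any Lipschitz $f:M\to[0,1]$,
\[
\frac1{2\sigma}\int_{\{|s|<\sigma\}}\chi\leq\int\chi|\nabla f|+\int\Bigl(|\one_E-f|+\tfrac12\one_{\{|s|<\sigma\}}\Bigr)(|\nabla\chi|+\Lambda'\chi).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We first recall a maximum principle. Let $\psi$ be smooth near $y\in\partial E\cap B_{2R}(p)$, with $|\nabla\psi(y)|=1$, and suppose that $\psi|_{\partial E}$ has a local maximum at $y$. Then the trace of $\nabla^2\psi(y)$ on $\nabla\psi(y)^\perp$ is at most $\Lambda$. Suppose not, and subtract $\psi(y)+d(\cdot,y)^4$ from $\psi$. In a small ball $U$ around $y$ we then have $\psi<0$ on $\partial E\setminus\{y\}$ and $\dive(\nabla\psi/|\nabla\psi|)>\Lambda$. Replacing $E$ by its complement if necessary, we may assume that $U\cap\{\psi>0\}$ is disjoint from $E$. For small $a>0$, the set $A=E\cap U\cap\{\psi>-a\}$ has positive volume and $A\Subset U$. For a.e.\ such $a$, the divergence theorem on $A$ gives $P(E;U)-P(E\setminus A;U)>\Lambda\vol(A)$. This is a contradiction.

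(1) The function $|s|$ is locally semiconcave off $\partial E$. So it suffices to bound $\Delta|s|$ at a point $x$ where $|s|$ is twice differentiable. Let $\gamma:[0,\ell]\to M$ be the shortest segment from a point $y\in\partial E$ to $x$, so that $\ell<R$, and let $\Pi_t$ be parallel transport along $\gamma$. For small $v\in T_yM$, let $L(v)$ be the length of the curve $t\mapsto\exp_{\gamma(t)}\Pi_tv$. Let $\varphi$ be smooth and touch $|s|$ from below at $x$. Then
\[
\psi(\exp_yv)=\varphi(\exp_x\Pi_\ell v)-L(v)
\]
is nonpositive on $\partial E$, vanishes at $y$, and has gradient $\gamma'(0)$ there. The maximum principle and the second variation formula give
\[
\mathrm{tr}_{\gamma'(\ell)^\perp}\nabla^2\varphi(x)+\int_0^\ell\Ric(\gamma',\gamma')\leq\Lambda .
\]
We may take $\nabla^2\varphi(x)$ arbitrarily close to $\nabla^2|s|(x)$. The latter vanishes on $(\gamma'(\ell),\gamma'(\ell))$, because $|s|$ is linear along $\gamma$. This proves (1).

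(2) For $0<\rho<\sigma$, let $\zeta$ be the piecewise linear function with $\zeta(0)=0$, $\zeta(\rho)=\sigma-\rho$ and $\zeta=0$ on $[\sigma,\infty)$. Testing (1) with $\chi\,\zeta(|s|)$ gives
\[
\int_{\{\rho<|s|<\sigma\}}\chi\leq\frac{\sigma-\rho}{\rho}\int_{\{|s|<\rho\}}\chi+\sigma\int_{\{|s|<\sigma\}}(|\nabla\chi|+\Lambda'\chi).
\]
By \eqref{mink}, the first term on the right tends to $2\sigma\int\chi\,dP(E;\cdot)$ as $\rho\to0$. Next, for $a>0$ and $b\in(0,1)$, compare $E$ with the set which equals $\{f>b\}$ in $\{\chi>a\}$ and equals $E$ elsewhere. Integrating in $a$ and $b$ with the coarea formula, we get
\[
\int\chi\,dP(E;\cdot)\leq\int\chi|\nabla f|+\int|\one_E-f|(|\nabla\chi|+\Lambda\chi).
\]
The two inequalities give (2).
\end{proof}

\subsection{Minimizing triples}

For a Lipschitz function $f$, put $\lip f(x)=\lim_{r\to0}\mathrm{Lip}(f|_{B_r(x)})$. This function is upper semicontinuous.

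\begin{defn}\label{def-triple}
A \emph{minimizing triple} $(X,p,s)$ consists of a pointed $\RCD(0,n)$ space $(X,d,m,p)$ and a $1$-Lipschitz function $s$ with $s(p)=0$, such that:
\begin{description}
\item[(M1)] $m(\{s=0\})=0$ and $|s|=d(\cdot,\{s=0\})$;
\item[(M2)] $|s|$ is superharmonic on $\{s\neq0\}$;
\item[(M3)] for any $\sigma>0$, any compactly supported Lipschitz $\chi\geq0$ and any Lipschitz $f:X\to[0,1]$,
\[
\frac1{2\sigma}\int_{\{|s|<\sigma\}}\chi\,dm\leq\int\chi\lip f\,dm+\int\Bigl(|\one_{\{s<0\}}-f|+\tfrac12\one_{\{|s|\leq\sigma\}}\Bigr)\lip\chi\,dm .
\]
\end{description}
\end{defn}

These conditions are preserved if $d$ and $s$ are multiplied by the same positive constant, and if $m$ is multiplied by any positive constant. By (M1), $|\nabla s|=1$ almost everywhere.

\begin{prop}\label{prop-limit}
Let $\delta_i\to0$ and $R_i\to\infty$. Let $M_i$ be $n$-manifolds with $\Ric\geq-\delta_i$, and let $E_i$ be $\delta_i$-minimizers in $B_{R_i}(p_i)$ with $p_i\in\partial E_i$. Then a subsequence of $(M_i,p_i,s_i)$ converges to a minimizing triple $(X,p,s)$, with $s_i\to s$ locally uniformly. Moreover, $\beta(p_i,r)\to\beta(p,r)$ for every $r>0$.
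\end{prop}

\begin{proof}
The convergence follows from compactness and the Arzel\`a-Ascoli theorem, and it implies the convergence of $\beta$. Nearest points on $\partial E_i$ subconverge to zeros of $s$, so $|s|=d(\cdot,\{s=0\})$. Lemma \ref{lem-dist}(1) gives (M2). Let $m_i$ be the renormalized volume. Lemma \ref{lem-dist}(2) with $f=0$ gives $m_i(\{|s_i|<\sigma\}\cap B_R(p_i))\leq C(n,R)\sigma$ for large $i$. Hence $m(\{s=0\})=0$.

Any Lipschitz function $f$ on $X$ is a locally uniform limit of equi-Lipschitz functions $f_i$ on $M_i$ whose slopes satisfy $\limsup|\nabla f_i|(x_i)\leq\lip f(x)$ whenever $x_i\to x$. Indeed, cover $X$ by balls of radius $\rho$, transplant $f$ from each ball by McShane extension without increasing its Lipschitz constant, glue with a partition of unity, and let $\rho=\rho_i\to0$ slowly (compare \cite[Section 10]{Che99}). Approximate $f$ and $\chi$ in this way. After truncation, $0\leq f_i\leq1$, and the $\chi_i$ are nonnegative with uniformly bounded supports. Now pass to the limit in Lemma \ref{lem-dist}(2). The left side is lower semicontinuous. Off the null set $\{s=0\}$, the upper limit of each integrand on the right is at most the corresponding integrand in (M3). This proves (M3).
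\end{proof}

Finally, we note that
\begin{equation}\label{mono}
r\beta(p,r)\leq R\beta(p,R)\qquad\text{for }r\leq R .
\end{equation}
This holds because every point of $\overline B_R(p)$ is within $R-r$ of $\overline B_r(p)$, and $s$ is $1$-Lipschitz.

\section{Minimizing triples on $k$-splitting $\RCD(0,n)$ spaces}\label{sec-3}

\subsection{Harmonic approximation}

\begin{prop}\label{prop-harm}
Let $(X,p,s)$ be a minimizing triple with $X=\R\times Z$ and $p=(0,z_0)$, and put $w=s-t$. Suppose that $|w|\leq\epsilon\leq10^{-3}$ on $B_8(p)$. Then there is a harmonic function $h$ on $B_1(p)$ such that
\begin{equation}\label{harm}
|w-h|\leq C\epsilon^{4/3}\quad\text{and}\quad|w(t,z)-w(t',z)|\leq C\epsilon^{4/3}
\end{equation}
at all points $(t,z)$, $(t',z)$ of $B_1(p)$, where $C=C(n)$.
\end{prop}

\begin{proof}
Write $m=dt\otimes m_Z$, normalized so that $m_Z(B_1(z_0))=1$. By doubling, $m_Z(B_3(z_0))\leq C$. Since $s$ is $1$-Lipschitz, $w$ is nonincreasing in $t$. Put $\sigma=\epsilon^{2/3}$, so that $10\epsilon\leq\sigma\leq10^{-2}$. Fix a $1$-Lipschitz function $\xi:Z\to[0,1]$ which equals $1$ on $B_2(z_0)$ and is supported in $\overline B_3(z_0)$.

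\textbf{Step 1.} We show that
\begin{equation}\label{inner}
\int\xi(z)\bigl(w(-\sigma,z)-w(\sigma,z)\bigr)\,dm_Z\leq C\sigma^2 .
\end{equation}
Fix $z\in\overline B_3(z_0)$. If $|t|\leq\sigma$, then $|s(t,z)|<2\sigma$. If $\sigma\leq t<2\sigma-w(\sigma,z)$, then $0<s(t,z)\leq t+w(\sigma,z)<2\sigma$. The symmetric statement holds for $t\leq-\sigma$. So $|s(\cdot,z)|<2\sigma$ on an interval in $[-3\sigma,3\sigma]$ of length $4\sigma+w(-\sigma,z)-w(\sigma,z)$.

Apply (M3) with $2\sigma$ in place of $\sigma$. Take $\chi=\chi_1(t)\xi(z)$, where $\chi_1$ is a $1$-Lipschitz cutoff which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Take $f=f(t)$ equal to $1$ for $t\leq-\sigma$, equal to $0$ for $t\geq\sigma$, and linear in between. Then $\int\chi\lip f\,dm=\int\xi\,dm_Z$. The last integrand of (M3) is bounded, and it vanishes outside $[-3\sigma,3\sigma]\times\overline B_3(z_0)$. Hence
\[
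\frac1{4\sigma}\int\xi\bigl(4\sigma+w(-\sigma,z)-w(\sigma,z)\bigr)\,dm_Z\leq\int\xi\,dm_Z+C\sigma ,
\]
which is \eqref{inner}.

\textbf{Step 2.} On $B_8(p)\cap\{t>\epsilon\}$ we have $s>0$, so $w$ is superharmonic there by (M2). Since $|\nabla s|=1$, we also have
\[
|\nabla w|^2=2-2\partial_ts=-2\partial_tw\qquad\text{a.e.}
\]
Let $\varphi=\varphi_1(t)\xi(z)$, where $\varphi_1$ equals $1$ on $[\sigma,5]$, vanishes outside $[\sigma/2,6]$, and is linear on the two remaining intervals. Testing superharmonicity with $\varphi^2(\epsilon-w)\geq0$ and using the Cauchy-Schwarz inequality, we get
\[
\int\varphi^2|\nabla w|^2\,dm\leq16\epsilon^2\int|\nabla\varphi|^2\,dm\leq C\epsilon^2/\sigma .
\]
Therefore $\int_{B_2(z_0)}(w(\sigma,z)-w(5,z))\,dm_Z\leq C\epsilon^2/\sigma$. The same argument bounds the integral of $w(-5,z)-w(-\sigma,z)$. Since $\sigma^2=\epsilon^2/\sigma=\epsilon^{4/3}$, these two bounds and \eqref{inner} give
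\begin{equation}\label{osc}
\int_{B_2(z_0)}\bigl(w(-5,z)-w(5,z)\bigr)\,dm_Z\leq C\epsilon^{4/3}.
\end{equation}

\textbf{Step 3.} On $B_2(p)$, define $w^+(t,z)=w(t+3,z)$ and $w^-(t,z)=w(t-3,z)$. Translations in $t$ are measure preserving isometries. So $w^+$ is superharmonic and $w^-$ is subharmonic, by (M2). By monotonicity in $t$,
\begin{equation}\label{sandwich}
w^+(t,z)\leq w(t',z)\leq w^-(t,z)\qquad\text{whenever }|t'-t|\leq3 .
\end{equation}
Thus $w^--w^+$ is nonnegative and subharmonic. By \eqref{osc}, its average on $B_2(p)$ is at most $C\epsilon^{4/3}$. The mean value inequality gives
\[
w^--w^+\leq C\epsilon^{4/3}\qquad\text{on }B_{3/2}(p).
\]
Together with \eqref{sandwich}, this proves the second inequality in \eqref{harm}.

Let $h$ be harmonic on $B_{3/2}(p)$ with $h-w^+\in W^{1,2}_0$. The comparison principle gives $h\leq w^+$. The subharmonic function $w^--C\epsilon^{4/3}$ is at most $w^+$, so the comparison principle also gives $w^--C\epsilon^{4/3}\leq h$. Hence $h\leq w^+\leq w\leq w^-\leq h+C\epsilon^{4/3}$.
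\end{proof}

\subsection{Proof of Theorem \ref{thm-gap}}

\begin{lem}\label{lem-line}
Let $X$ be an $\RCD(0,n)$ space, and let $s$ be a $1$-Lipschitz function with $s(p)=0$ and $\beta(p,R)=0$ for all $R\geq1$. Then $X$ contains a line through $p$. If in addition $X=\R^k\times Y$ and $\theta_{k+1}(p,1)>0$, then $s=\langle a,x\rangle$ for a unit vector $a\in\R^k$.
\end{lem}

\begin{proof}
For each $R\geq1$ there are segments of length $R$ from $p$ along which $s$ increases, respectively decreases, with unit speed. In the limit we obtain a line $\gamma$ with $\gamma(0)=p$ and $s(\gamma(\tau))=\tau$. If $\theta_{k+1}(p,1)>0$, then $Y$ contains no line, by the splitting theorem. So $\gamma(\tau)=(\tau a,y_0)$ for a unit vector $a$. Now let $\tau\to\infty$ in
\[
\tau-d(\cdot,\gamma(\tau))\leq s\leq d(\cdot,\gamma(-\tau))-\tau .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
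Put
\[
F(R)=\min_{|a|=1}\frac1R\sup_{B_R(p)}|s-\langle a,x\rangle| .
\]
It suffices to show that $F(R)=0$ for all $R\geq1$. Suppose that this fails for a sequence $(X_j,p_j,s_j)$, with the same $k$ and $\eta$, such that $\sup_{R\geq1}\beta(p_j,R)\to0$. Then $\epsilon_j:=\sup_{R\geq1}F_j(R)$ lies in $(0,2]$. Choose $R_j\geq1$ with $F_j(R_j)\geq\epsilon_j/2$, and rescale so that $R_j=1$. The hypotheses are preserved, and now
\begin{equation}\label{worst}
F_j(1)\geq\epsilon_j/2,\qquad F_j(R)\leq\epsilon_j\quad\text{for all }R\geq1 .
\end{equation}
Along a subsequence, $X_j=\R^k\times Y_j$ converges to $X=\R^k\times Y$, with $\theta_{k+1}(p,R)\geq\eta$ for $R\geq1$, and $s_j$ converges locally uniformly. By Lemma \ref{lem-line}, the limit of $s_j$ is of the form $\langle a,x\rangle$. So $F_j(1)\to0$, and $\epsilon_j\to0$.

Let $a_j(R)$ be a unit vector realizing $F_j(R)$. After a rotation, $a_j(1)=e_1$. Restricting to the copy of $\R^k$ through $p_j$, we see from \eqref{worst} that $|a_j(2R)-a_j(R)|\leq3\epsilon_j$ for $R\geq1$. Summing over dyadic radii, we find that $w_j=(s_j-x^1)/\epsilon_j$ satisfies
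\begin{equation}\label{growth}
|w_j|\leq CR\log(2R)\qquad\text{on }B_R(p_j),\quad R\geq1 .
\end{equation}

Fix $R\geq1$, and apply Proposition \ref{prop-harm} at scale $R$ with $t=x^1$. For large $j$, the function $w_j$ is within $C(n,R)\epsilon_j^{1/3}$ of a harmonic function on $B_R(p_j)$. Its oscillation along the $x^1$-lines in this ball obeys the same bound. By \eqref{growth} and the gradient estimate, these harmonic functions are equi-Lipschitz on $B_{R/2}(p_j)$. So a subsequence of $w_j$ converges locally uniformly to a harmonic function $w$ on $X$. This function vanishes at $p$, does not depend on $x^1$, and satisfies \eqref{growth}.

By Theorem \ref{thm-HH}, $w=\langle b,x\rangle$ for some $b\in\R^k$, and $b\perp e_1$. The unit vectors
\[
a_j=\frac{e_1+\epsilon_jb}{|e_1+\epsilon_jb|}=e_1+\epsilon_jb+O(\epsilon_j^2)
\]
then satisfy $\sup_{B_1(p_j)}|s_j-\langle a_j,x\rangle|=o(\epsilon_j)$. This contradicts \eqref{worst}.
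\end{proof}

\section{The $\epsilon$-regularity theorems}\label{sec-4}

\begin{proof}[Proof of Theorem \ref{thm-Ric}]
Fix $n$ and $\Phi$. We say that $H(\delta)$ holds if $\Ric\geq-\delta$, the point $p\in\partial E$ satisfies \eqref{GR}, and $E$ is a $\delta$-minimizer in $B_2(p)$. This condition is preserved if $\delta$ is increased, or if a ball $B_r(p)$ with $r\leq1$ is rescaled to unit size. Consider the following statement.

\smallskip
\noindent$(P_k)$ \emph{For every $\epsilon>0$ there is $\delta>0$ such that $H(\delta)$, $\beta(p,1)\leq\delta$ and $\theta_k(p,1)\leq\delta$ together imply $\beta(p,r)\leq\epsilon$ for all $r\in(0,1]$.}
\smallskip

We prove $(P_k)$ by downward induction. If $\Ric\geq-1$, then by volume comparison a $\rho$-separated subset of $B_1(p)$ has at most $C(n)\rho^{-n}$ points, for $\rho\leq1$. Hence $\theta_{n+1}(p,1)\geq c(n)>0$, and $(P_{n+1})$ holds vacuously.

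Assume $(P_{k+1})$, where $1\leq k\leq n$, and fix $\epsilon>0$. Let $\eta\leq\epsilon$ be a value of $\delta$ for which $(P_{k+1})$ holds with this $\epsilon$. Put $\epsilon'=\min\{\eta,\epsilon_0(n,\eta)\}$, with $\epsilon_0$ as in Theorem \ref{thm-gap}. Suppose that $(P_k)$ fails for $\epsilon$ along a sequence $(M_i,p_i,E_i)$ with $\delta_i\to0$. Let $\rho_i$ be the largest $r\in(0,1]$ with $\beta(p_i,r)\geq\epsilon'$. For large $i$,
\begin{equation}\label{firstbad}
\beta(p_i,\rho_i)=\epsilon',\qquad\beta(p_i,r)\leq\epsilon'\quad\text{for }r\in[\rho_i,1].
\end{equation}
By \eqref{mono}, $\rho_i\leq\delta_i/\epsilon'\to0$.

Suppose that $\theta_{k+1}(p_i,r)\leq\eta$ for some $r\in[\rho_i,1]$, with $i$ large. Then $(P_{k+1})$, applied at scale $r$, gives $\beta(p_i,\cdot)\leq\epsilon$ on $(0,r]$. By \eqref{firstbad}, the same bound holds on $[r,1]$. This contradicts the choice of the sequence. Therefore $\theta_{k+1}(p_i,r)>\eta$ for all $r\in[\rho_i,1]$.

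Rescale $\rho_i$ to $1$, and let $(X,p,s)$ be a limit given by Proposition \ref{prop-limit}. By \eqref{GR}, $\theta_k(p_i,r)\leq\Phi(\delta_i)\to0$ for all $r\leq1$. So $X$ is $k$-splitting. Moreover, $\theta_{k+1}(p,R)\geq\eta$ and $\beta(p,R)\leq\epsilon'$ for all $R\geq1$. By Theorem \ref{thm-gap}, $s=\langle a,x\rangle$, and hence $\beta(p,1)=0$. But $\beta(p,1)=\epsilon'$ by \eqref{firstbad}. This proves $(P_k)$.

Now suppose that $H(\delta)$ holds and $\beta(p,1)\leq\delta$. By \eqref{mono}, $\beta(p,R\sqrt\delta)\leq\sqrt\delta/R$ for $R\leq1/\sqrt\delta$. By compactness, Lemma \ref{lem-line} and the splitting theorem, $\theta_1(p,\sqrt\delta)$ tends to $0$ uniformly as $\delta\to0$. So for small $\delta$ we can apply $(P_1)$ at scale $\sqrt\delta$. Since $\beta(p,r)\leq\sqrt\delta$ on $[\sqrt\delta,1]$, we conclude that $\beta(p,r)\leq\epsilon$ for all $r\in(0,1]$.

It remains to prove that $p$ is regular. There is $\epsilon(n)>0$ such that every minimizing cone in $\R^n$ with $\beta(0,1)\leq\epsilon(n)$ is a half-space. Otherwise a sequence of singular minimizing cones would converge to a cone which is touched at the origin by a ball from each side. Such a cone is a half-space, and this contradicts De Giorgi's theorem. We may assume $\epsilon\leq\epsilon(n)$. Then a tangent cone of $E$ at $p$ is a half-space, so $p$ is regular by the classical theory.
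\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sec}]
Let $x\in\partial E\cap B_\delta(p)$. By \eqref{mono}, $\beta(p,\frac12)\leq2\delta$. Since $s$ is $1$-Lipschitz, $\beta(x,\frac12)\leq4\delta$. The set $E$ is a $\delta$-minimizer in $B_1(x)$. As recalled in the introduction, \eqref{GR} holds at $x$ with a function $\Phi$ depending only on $n$. Apply Theorem \ref{thm-Ric} at $x$ at scale $\frac12$.
\end{proof}

\section{Applications of the $\epsilon$-regularity theorem}\label{sec-5}

\begin{lem}\label{lem-Rl}
Let $(\R^l,0,s)$ be a minimizing triple with $1\leq l\leq7$. Then $s=\langle a,x\rangle$ for a unit vector $a$.
\end{lem}

\begin{proof}
By the splitting theorem, $m$ is a multiple of the Lebesgue measure. Put $E=\{s<0\}$. The functions $\frac12-\frac1{2\sigma}\max\{-\sigma,\min\{s,\sigma\}\}$ converge to $\one_E$ in $L^1_{\mathrm{loc}}$ as $\sigma\to0$, and their gradients have norm $\frac1{2\sigma}\one_{\{|s|<\sigma\}}$. So (M3) gives, for smooth $\chi$ and $f$,
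\[
\int\chi\,dP(E;\cdot)\leq\int\chi|\nabla f|+\int|\one_E-f||\nabla\chi| .
\]
Given a competitor $F$, take $\chi=1$ near $E\triangle F$, and let $f$ run through mollifications of $\one_F$. We find that $E$ minimizes perimeter in $\R^l$. Since $l\leq7$, up to a null set $E$ is empty, the whole space, or a half-space (\cite{Sim68}, \cite{Mag12}).

We claim that $s$ changes sign in every ball $B_r(y)$ with $s(y)=0$. Suppose for instance that $s\geq0$ there, and put $V(\rho)=m(\{|s|\leq\sigma\}\cap B_\rho(y))$. The set $\{|s|=\sigma\}$ is null, because $|\nabla s|=1$ a.e. Apply (M3) with $f=0$ and with the radial cutoff $\chi$ which decreases linearly from $1$ to $0$ on $[\rho,\rho+2\sigma]$. It gives $V(\rho)\leq\frac12V(\rho+2\sigma)$ whenever $\rho+2\sigma<r$. By iteration,
\[
m(B_\sigma(y))=V(\sigma)\leq2^{2-r/(2\sigma)}m(B_r(y)),
\]
which is false for small $\sigma$. If $s\leq0$, we take $f=1$ instead. This proves the claim.

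It follows that $E$ is a half-space and that $\{s=0\}$ is its boundary. Now (M1) gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-seven}]
Suppose that the tangent cone at $x$ is $\R^l$ with $1\leq l\leq7$. If $r_i\to0$ slowly enough, then $(r_i^{-1}M_i,x_i)$ converges to $\R^l$. In the rescaled metric, $\sec\geq-r_i^2$ and $E_i$ is a $\Lambda r_i$-minimizer in balls around $x_i$ whose radii tend to infinity. Proposition \ref{prop-limit} and Lemma \ref{lem-Rl} give $\beta(x_i,r_i)\to0$. By Theorem \ref{thm-sec}, $x_i$ is regular for large $i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-iso}]
By Theorem \ref{thm-seven}, it suffices to show that these regions are $\Lambda$-minimizers in $M_i$ with $\Lambda$ independent of $i$. Let $J(v)$ be the least value of $P(F)/\vol(M_i)$ among sets $F$ with $\vol(F)=v\,\vol(M_i)$. The diameters of the $M_i$ are bounded above and away from $0$. Hence $C^{-1}\leq J\leq C$ on $[\frac a4,1-\frac a4]$, with $C$ independent of $i$. The lower bound is the Poincar\'e inequality (\cite{Bus82}), and the upper bound follows by testing with geodesic balls and using volume comparison. Moreover, $J$ is continuous and satisfies $J''\leq(n-1)/J$ in the barrier sense (\cite{Bay04}). So $J$ is uniformly semiconcave on this interval, and uniformly Lipschitz on $[\frac a2,1-\frac a2]$.

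Let $F$ be a competitor for $E$. If $\vol(E\triangle F)\leq\frac a2\vol(M_i)$, the Lipschitz bound gives $P(E)\leq P(F)+\Lambda\vol(E\triangle F)$. Otherwise $P(E)\leq C\vol(M_i)\leq\frac{2C}a\vol(E\triangle F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-anc}]
Let $T\neq0$ be a mass-minimizing cycle. Its class is dual to a nonzero homomorphism $\pi_1(M)\to\Z$. Let $\hat M$ be the associated infinite cyclic cover, and let $\tau$ generate the deck group. The lift of $T$ is the boundary of the current given by a function $u\in BV_{\mathrm{loc}}(\hat M;\Z)$, and $u\circ\tau=u+q$ for some integer $q\neq0$.

The function $u$ has least gradient (compare \cite{Fed74,AB06}). To see this, let $\varphi\in BV$ have compact support in an open set $U\Subset\hat M$. Choose $N$ such that the sets $\tau^{jN}\overline U$ are disjoint, and put $v=u+\frac1N\sum_{j\in\Z}\varphi\circ\tau^j$. Up to a constant, $v$ is an average of $N$ translates of $u+\sum_j\varphi\circ\tau^{jN}$. So its total variation over $M$ is at most
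\[
\mathbf M(T)+\tfrac1N\bigl(|D(u+\varphi)|(U)-|Du|(U)\bigr).
\]
By the coarea formula, this variation is the average over $b\in(0,1)$ of the masses of the cycles defined by $\lfloor v+b\rfloor$. These cycles are homologous to $T$. Hence $|Du|(U)\leq|D(u+\varphi)|(U)$.

It follows that the nested sets $\{u>j\}$ minimize perimeter in $\hat M$ (\cite{BDG69}). Their boundaries form a locally finite family, whose union is the lifted support of $T$. By the strong maximum principle, it suffices to prove that each of these boundaries is smooth. Note that every deck translate of such a set $E$ either contains $E$ or is contained in $E$.

Suppose that there are counterexamples $M_i$ with $\diam(M_i)^2\sec\geq-1/i$, and singular points $x_i\in\partial E_i\subset\hat M_i$. Rescale so that $\diam(M_i)=i^{-1/4}$, and hence $\sec\geq-i^{-1/2}$. Along a subsequence, $(\hat M_i,x_i,\Z)$ converges equivariantly (\cite{FY92}) to $(X,x,G)$. Here $X$ is noncompact, and $G$ is abelian and transitive. By the splitting theorem, $X=\R^l\times K$ with $l\geq1$ and $K$ compact. Shrinking the metrics by further factors which tend to $0$ slowly, we may assume $X=\R^l$. Each element of $G$ commutes with a transitive group, so it has constant displacement. Thus $G$ is the group of translations.

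Let $(\R^l,0,s)$ be a limit given by Proposition \ref{prop-limit}, and put
\[
Q=\{v\in\R^l: s(\cdot+v)\geq s\}.
\]
This is a closed semigroup, and $Q\cup(-Q)=\R^l$ by the ordering of the translates of $E_i$. If $v\in Q$, then $v/2\in Q$: otherwise $-v/2\in Q$, and then $v/2=v-v/2\in Q$. So $Q$ is a closed convex cone, and it contains a closed half-space $\{\langle a,\cdot\rangle\geq0\}$ with $|a|=1$. Hence $s$ is a nondecreasing function of $\langle a,\cdot\rangle$. By (M1), $s=\langle a,\cdot\rangle$. Therefore $\beta(x_i,1)\to0$, and Theorem \ref{thm-sec} shows that $x_i$ is regular for large $i$. This is a contradiction.
\end{proof}

\section{An example with nonnegative Ricci curvature}\label{sec-6}

We deform the cross-section of the Euclidean cone $\R^8$ slowly, as in Colding and Naber \cite{CN13}, until its diameter is almost $\pi$. We then show that the Simons cone stays minimizing, by a sub-calibration in the sense of \cite{DPP09}.

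Call a metric on $S^7\subset\R^4\times\R^4$ \emph{symmetric} if it is invariant under $O(4)\times O(4)$ and under the exchange of the two factors. Such a metric has the form
\begin{equation}\label{warp}
dt^2+a(t)^2g_{S^3}+b(t)^2g_{S^3},\qquad|t|\leq L,\quad b(t)=a(-t),
\end{equation}
where $t$ is the signed distance from the Clifford hypersurface. The following lemma is proved in the appendix.

\begin{lem}\label{lem-path}
For every $c\in(0.995,1)$, there is a smooth path $g_\sigma$, $0\leq\sigma\leq\sigma_1$, of symmetric metrics, starting at the unit round metric, such that:
\begin{enumerate}
\item $g_\sigma=e^{-2\sigma/7}g_0$ for small $\sigma$, and $\Ric_{g_\sigma}>6$ for $\sigma>0$;
\item the volume form of $g_\sigma$ is $e^{-\sigma}$ times that of $g_0$;
\item $L\geq c\pi/4$ for all $\sigma$, and $L=c\pi/2$ for $\sigma=\sigma_1$;
\item $-3(\log ab)'\leq(\frac6c+\frac1{100})\tan\frac{2t}c$ for $0<t<c\pi/4$.
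\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm-example}]
We first treat $n=8$. Fix $c\in(0.995,1)$ with $1-\sin(c\pi/2)\leq\delta$. Put $\tau=\log r$, and denote derivatives in $\tau$ by dots. For small $\epsilon>0$, choose a smooth function $\sigma(\tau)$ which vanishes for $\tau\leq0$, tends to $\sigma_1$ as $\tau\to\infty$, and satisfies
\[
0\leq\dot\sigma\leq\epsilon,\qquad-\dot\sigma/2\leq\ddot\sigma\leq\epsilon .
\]
For example, let $\dot\sigma$ rise to $\epsilon/2$, stay constant for a suitable time, and then decay like $e^{-\tau/2}$. The metric $g=dr^2+r^2g_{\sigma(\log r)}$ on $\R^8$ is complete, and it is Euclidean near the origin. Below, $C$ depends on the path $g_\sigma$ but not on $\epsilon$.

\emph{Ricci curvature.} The shape operator of the distance spheres is $r^{-1}(I+H)$, where $H=\frac12g_\sigma^{-1}\dot g_\sigma$. By (2), $\mathrm{tr}\,H=-\dot\sigma$. Let $e$ be a unit vector tangent to a distance sphere. For small $\epsilon$, the Riccati, Codazzi and Gauss equations give
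\begin{align*}
r^2\Ric(\partial_r,\partial_r)&=\dot\sigma+\ddot\sigma-|H|^2\geq\dot\sigma/4,\\
r^2|\Ric(\partial_r,e)|&\leq C\dot\sigma,\\
r^2\Ric(e,e)&\geq\min\Ric_{g_\sigma}-6-C\epsilon .
\end{align*}
Choose $\sigma_0>0$ such that $g_\sigma=e^{-2\sigma/7}g_0$ for $\sigma\leq\sigma_0$. Where $\sigma\geq\sigma_0$, the quantity $\min\Ric_{g_\sigma}-6$ has a positive lower bound, so the three inequalities give $\Ric\geq0$ for small $\epsilon$. Where $\sigma\leq\sigma_0$, we have $g=dr^2+\phi(r)^2g_0$ with $0<\phi'\leq1$, and $\phi''\leq0$ by the first inequality. So $\Ric\geq0$ there too.

\emph{Minimality.} Regard $t$ as a function on $\R^8\setminus\{0\}$, and put $E=\{t<0\}$. Then $\partial E$ is the Simons cone, which is singular at $p=0$. Define
\[
\alpha(t)=\arctan\Bigl(\frac74\tan\frac{2t}c\Bigr)\quad\text{for }|t|<\frac{c\pi}4,
\]
and $\alpha=\pm\pi/2$ for $\pm t\geq c\pi/4$. Then $0\leq\alpha'\leq\frac7{2c}$. Let $e_t$ be the unit vector tangent to the distance spheres in the direction of increasing $t$, and put
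\[
W=\cos\alpha\;e_t+\sin\alpha\;\partial_r .
\]
By (3), this unit vector field is locally Lipschitz away from the origin. Along $\partial E$ it is the outer normal of $E$. Where $t>c\pi/4$, we have $r\dive W=7-\dot\sigma>0$. Where $0<t<c\pi/4$,
\[
r\dive W=(7-\dot\sigma-\alpha')\sin\alpha+\bigl(3(\log ab)'+\alpha'\dot t\,\bigr)\cos\alpha .
\]
Here $\dot t$ is the derivative at a fixed point of $S^7$. Since $t$ is the $g_\sigma$-distance from a fixed hypersurface, $|\dot t|\leq C\epsilon t$. So (4) gives
\[
r\dive W\geq\cos\alpha\,\tan\frac{2t}c\Bigl[\frac74\Bigl(7-\frac7{2c}\Bigr)-\frac6c-\frac1{100}-C\epsilon\Bigr].
\]
The bracket is at least $\frac1{20}-C\epsilon$, because $c>0.995$. Thus $\dive W\geq0$ outside $E$ for small $\epsilon$, and by symmetry $\dive W\leq0$ in $E$. Since $W$ is bounded, the origin is negligible in the divergence theorem. For $E\triangle F\Subset U$ we obtain
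\[
P(F;U)-P(E;U)\geq\int_{F\setminus E}\dive W-\int_{E\setminus F}\dive W\geq0 .
\]

\emph{Flatness at infinity.} The rescalings $R^{-2}g$ converge to the cone over $(S^7,g_{\sigma_1})$ as $R\to\infty$. In this cone the signed distance from $\partial E$ is $r\sin t$, where $|t|\leq c\pi/2$. Hence $\beta(0,R)\to1-\sin(c\pi/2)\leq\delta$.

For $n>8$, take the product with $\R^{n-8}$. The same vector field shows that $E\times\R^{n-8}$ is minimizing, and $\beta$ does not change.
\end{proof}

\section{Appendix: A path of metrics on $S^7$}

In this appendix we prove Lemma \ref{lem-path}. Metrics of positive Ricci curvature with almost maximal diameter and small warping functions were first constructed by Anderson \cite{And90} and Otsu \cite{Ots91}. Here we need a whole path of symmetric metrics, with the estimate (4).

A \emph{profile} is a smooth function $a$ on $[-L,L]$ which is positive on $[-L,L)$, even at $-L$, and odd at $L$ with $a'(L)=-1$. These are the conditions for \eqref{warp} to be smooth on $S^7$. The eigenvalues of the Ricci tensor of \eqref{warp} are
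\begin{equation}\label{ric}
-3\Bigl(\frac{a''}a+\frac{b''}b\Bigr),\qquad-\frac{a''}a+2\frac{1-a'^2}{a^2}-3\frac{a'b'}{ab},
\end{equation}
and the second expression with $a$ and $b$ exchanged. For a profile $A$ we write $B(t)=A(-t)$ and $S(A)=-(A''/A+B''/B)$.

\begin{proof}[Proof of Lemma \ref{lem-path}]
\textbf{Step 1: two profiles on $[-\frac\pi2,\frac\pi2]$.} The profile $A_0(x)=2\sin(\frac\pi4-\frac x2)$ defines the round sphere of radius $2$. It satisfies $S(A_0)=\frac12$ and $-(\log A_0B_0)'=\tan x$. Put $\mu=(1-c^2)/2$. We construct a profile $A_1$ with
\begin{equation}\label{A1}
S(A_1)\geq2(1-\mu),\qquad-(\log A_1B_1)'\leq2\tan x\quad\text{for }0\leq x<\tfrac\pi2 .
\end{equation}

Put $y=\frac\pi2-x$, and choose $y_1\in(0,\frac\pi2)$ with $\mu\cot^2y_1\geq8$. Since $\cot y$ is not integrable at $0$, there are $y_0\in(0,y_1)$ and a smooth nondecreasing function $h$ with $h=0$ on $[0,y_0]$, $h=1-\mu$ on $[y_1,\frac\pi2]$, and $h'\leq\frac\mu4\cot y$. Choose a smooth nonincreasing function $f$, even at $0$, with $f(0)=1$, $f=1-\mu$ on $[y_0,\frac\pi2]$, and $(1-f)\cot^2y\geq4$ on $(0,y_0]$. For $x\geq0$, define $A_1$ and $B_1$ by
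\[
\frac{d}{dy}\log A_1=f\cot y,\qquad\frac{d}{dy}\log B_1=h\cot y ,
\]
normalized so that $A_1/y\to1$ as $y\to0$ and $B_1=A_1$ at $x=0$. Near $x=0$, both are the same multiple of $\cos^{1-\mu}x$. So $A_1(-x)=B_1(x)$ extends $A_1$ to a profile. A direct computation gives
\[
S(A_1)=f+h+\bigl(f(1-f)+h(1-h)\bigr)\cot^2y-(f'+h')\cot y .
\]
On $(0,y_0]$, this is at least $f(1-f)\cot^2y\geq2$. On $[y_0,y_1]$, it is at least $(\frac\mu2-\frac\mu4)\cot^2y\geq2$. On $[y_1,\frac\pi2]$, it is at least $2(1-\mu)$. Since $f+h\leq2$, we obtain \eqref{A1}.

\textbf{Step 2: interpolation.} For $\lambda\in[0,1]$, put $\ell=\frac c2\sqrt{1+3\lambda}$ and
\[
A(t)=\ell\,(A_0^{1-\lambda}A_1^\lambda)(t/\ell),\qquad|t|\leq L=\ell\pi/2 .
\]
This is a profile, and $L$ increases from $c\pi/4$ to $c\pi/2$. For $\lambda=0$ it defines the round sphere of radius $c$. The expression $-A''/A=-(\log A)''-((\log A)')^2$ is concave in $\log A$. Hence
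\begin{equation}\label{S}
S(A)\geq\ell^{-2}\Bigl(\frac{1-\lambda}2+2\lambda(1-\mu)\Bigr)\geq\frac{2(1-\mu)}{c^2}>2 .
\end{equation}
For $0<t<c\pi/4$, the convexity of $\tan$ and the inequality $\ell\geq c/2$ give
\begin{equation}\label{mean}
-(\log AB)'\leq\frac{1+\lambda}\ell\tan\frac t\ell\leq\frac{(1+\lambda)c}{2\ell^2}\tan\frac{2t}c\leq\frac2c\tan\frac{2t}c .
\end{equation}

\textbf{Step 3: shrinking the spheres.} For $\gamma\in(0,1-c)$ and $\kappa\geq0$, put
\[
a=A(1+\kappa A^2)^{-\gamma/2},\qquad\zeta_A=\frac{\kappa A^2}{1+\kappa A^2}.
\]
Then $a$ is a profile, $a'/a=(1-\gamma\zeta_A)A'/A$, and
\begin{align*}
-\frac{a''}a&=-(1-\gamma\zeta_A)\frac{A''}A+\gamma\zeta_A(3-2\zeta_A-\gamma\zeta_A)\frac{A'^2}{A^2}\geq-(1-\gamma\zeta_A)\frac{A''}A,\\
\frac{1-a'^2}{a^2}&\geq\frac{(1+\kappa A^2)^\gamma-1}{A^2}+\frac{1-A'^2}{A^2}.
\end{align*}
The functions $A''/A$, $(1-A'^2)/A^2$ and $A'B'/(AB)$ are bounded, uniformly in $\lambda$. So by \eqref{S}, the first eigenvalue in \eqref{ric} exceeds $6$ for all $\kappa$ and $\lambda$, once $\gamma$ is small.

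Next,
\[
-(\log ab)'=-(\log AB)'+\gamma\bigl(\zeta_AA'/A+\zeta_BB'/B\bigr).
\]
The last bracket is odd in $t$. Its derivative on $|t|\leq c\pi/8$ is bounded, and for $t>0$ it is at most $C/(L-t)$ in absolute value, both uniformly in $\kappa$ and $\lambda$. It is therefore at most $C\tan(2t/c)$ on $(0,c\pi/4)$. By \eqref{mean}, the estimate (4) holds for all $\kappa$ and $\lambda$, once $\gamma$ is small. We fix such a $\gamma$.

The function $((1+\kappa A^2)^\gamma-1)/A^2$ is decreasing in $A$, so it tends to infinity uniformly as $\kappa\to\infty$. Hence there is $\kappa_0$ such that $\Ric>6$ for all $\lambda$ and all $\kappa\geq\kappa_0$. For $\lambda=0$, we have $-A''/A=(1-A'^2)/A^2=-A'B'/(AB)=c^{-2}$. So in this case $\Ric\geq6(1-\gamma)^2/c^2>6$ for every $\kappa\geq0$.

\textbf{Step 4: the path.} First shrink the round sphere from radius $1$ to radius $c$. At radius $\rho\geq c$, we have $-3(\log ab)'=\frac6\rho\tan\frac{2t}\rho$, so (4) holds. Next keep $\lambda=0$ and increase $\kappa$ from $0$ to $\kappa_0$. Finally increase $\lambda$ from $0$ to $1$, with $\kappa=\kappa_0e^{K\lambda}$.

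The volume has negative derivative in the first two stages. For the third stage, enlarge $\kappa_0$ so that $\zeta_A+\zeta_B\geq\frac23$ everywhere. Then $\partial\log\vol/\partial\log\kappa\leq-\gamma$, while $\partial_\lambda\log\vol$ is bounded independently of $\kappa$. So the volume has negative derivative if $K$ is large.

Round off the two corners of this path in the parameters $(\rho,\kappa,\lambda)$, keeping $\rho\geq c$. The conditions on the Ricci curvature and on the derivative of the volume are open, and the proofs of (3) and (4) are not affected. Reparametrize the path so that $\vol(g_\sigma)=e^{-\sigma}\vol(g_0)$.

It remains to arrange (2). We use Moser's method, with the vector field given by the gradient of the solution of Poisson's equation. This field is invariant under the symmetries, and it vanishes during the initial round stage. Pulling back by its flow makes the volume forms proportional to each other and preserves all the other properties.
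\end{proof}

\end{document}
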